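# Generic metrics are globally determined by their marked length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Burns–Katok conjecture for generic metrics in every dimension $n\ge3$: a generic Anosov metric is isometric to every Anosov metric with the same marked length spectrum. The second metric is not assumed to be generic or close to the first. We prove Michel's boundary rigidity conjecture in the same generic form. Without any genericity or pinching assumption, we also prove that every conjugacy between contact Anosov flows is a $C^1$ contact diffeomorphism. Hence the marked length spectrum always determines the volume.

## 1. Introduction

Manifolds are connected, and metrics and contact forms are $C^\infty$. For a closed manifold $M$, let $\mathcal A(M)$ be the set of metrics with Anosov geodesic flow, with the $C^\infty$ topology. It is a Baire space, and the negatively curved metrics form an open subset. The *marked length spectrum* $L_g$ assigns to each nontrivial free homotopy class the length of its closed geodesic. Burns and Katok [BK] conjectured that $L_g$ determines a negatively curved metric up to isometry.

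The linearization of $L_g$ is the X-ray transform, which is studied through Guillarmou's operator $\Pi$ [Gu]. Richardson [Ri] inverted the associated normal operator on hyperbolic surfaces. Here we use $\Pi$ for the nonlinear problem.

A *conjugacy* between two flows is a homeomorphism $\Psi$ with $\Psi\varphi_t=\varphi'_t\Psi$. A conjugacy of geodesic flows is *trivial* if it equals $\varphi'_\tau\circ dF$ for an isometry $F$ and a constant $\tau$. Two Anosov metrics on $M$ with the same marked length spectrum admit a conjugacy homotopic to the identity; see [GKL, GLP]. Likewise, a length-preserving isomorphism between the fundamental groups of closed negatively curved manifolds is realized by a conjugacy; see [Ha].

### Previous results

*Marked length spectrum.* Surfaces were settled by Otal [Ot] and Croke [Cr], and in the Anosov case by Guillarmou, Lefeuvre and Paternain [GLP]. For $n\ge3$, global rigidity was known within a conformal class [Ka] and when one metric is locally symmetric [Ha, BCG]. Guillarmou and Lefeuvre [GL] proved *local* rigidity for nonpositively curved Anosov metrics. By Cekić and Lefeuvre [CL], local rigidity also holds at generic Anosov metrics.

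*Conjugacies.* Feldman and Ornstein [FO] proved $C^1$ regularity for three-dimensional flows. Hamenstädt [Ha] proved equality of volumes when the Anosov splitting is $C^1$. Gogolev and Rodriguez Hertz [GR1, GR2] proved regularity for higher-dimensional contact flows under bunching or pinching assumptions.

*Boundary rigidity.* Michel [Mi] conjectured that a simple metric on a ball is determined by the distances between boundary points. Known cases include surfaces [PU], nearly flat metrics [BI], and metrics with a strictly convex foliation [SUV]. Stefanov and Uhlmann [SU] proved local rigidity at generic simple metrics, and uniqueness for an open dense set of *pairs*. Neither statement excludes that a generic metric has a distant partner with the same data.

### New results

**Theorem A.** *Let $M$ be closed of dimension $n\ge3$. There is a residual set $\mathcal R\subset\mathcal A(M)$ such that, for $g\in\mathcal R$, every conjugacy from the geodesic flow of $g$ to that of any closed Anosov manifold $(M',g')$ is trivial.*

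*In particular, if $g\in\mathcal R$, $g'\in\mathcal A(M)$ and $L_g=L_{g'}$, then $g=F^*g'$ for a diffeomorphism $F$ homotopic to the identity. A negatively curved $g\in\mathcal R$ is determined by its marked length spectrum among all closed negatively curved manifolds.*

**Theorem B.** *Let $\alpha,\alpha'$ be contact forms with Anosov Reeb flows on closed manifolds $N,N'$. Every conjugacy $\Psi:N\to N'$ is a $C^1$ diffeomorphism with $\Psi^*\alpha'=\alpha$.*

*In particular, any two Anosov metrics with the same marked length spectrum have the same volume.*

**Theorem C.** *On the closed ball $D$ of dimension $n\ge3$, a residual set of simple metrics $g$ has the following property. Every simple metric with the same boundary distances as $g$ is isometric to $g$ by a diffeomorphism fixing $\partial D$ pointwise.*

We do not settle the two conjectures for the remaining meagre sets of metrics.

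For Theorem B, we show that a conjugacy almost preserves the symplectic area of small triangles. Control at one scale then propagates to all smaller scales, and Lyapunov exponents supply the first scale. For Theorem A, we show that a nontrivial conjugacy cannot match the ranges of the two X-ray transforms. So $g$ can be perturbed in arbitrarily many directions that its partner cannot follow. A counting argument finishes the proof. Injectivity of the X-ray transform is never used.

Primes denote objects attached to the second flow.

## 2. Proof of Theorem B

Write $\dim N=\dim N'=2m+1$ and fix auxiliary metrics. We use the following standard facts. We have $\ker\alpha=E^s\oplus E^u$. For both flows, these bundles are $\nu$-Hölder for some $\nu\in(0,1)$. The local strong leaves $W^s_{\rm loc},W^u_{\rm loc}$ are uniformly smooth Legendrian submanifolds. The map $\Psi$ sends strong leaves to strong leaves, and small local leaves into local leaves.

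Cover $N$ by finitely many small flow boxes, each mapped by $\Psi$ into a flow box of $N'$. On these boxes use coordinates $(t,y)\in\mathbb R\times\mathbb R^{2m}$ in which the contact form is $dt+\frac12\omega(y,dy)$, with $\omega$ the standard symplectic form. Then
$$\Psi(t,y)=(t+u(y),\psi(y)),$$
where $u$ is continuous and $\psi$ is a homeomorphism onto its image. We always work a fixed distance from the boundary of a box, so constants are uniform.

### 2.1. Areas of triangles

The next lemma is a form of the classical relation between temporal distance and symplectic area; compare [Li, Lemma B.7].

**Lemma 1.** *If $\delta$ is small and $|y_i-y|,\,|\psi y_i-\psi y|\le\delta$ for $i=1,2$, then*
$$u(y_1)-u(y)+\tfrac12\omega(\psi y,\psi y_1)-\tfrac12\omega(y,y_1)=O(\delta^{2+\nu}),\tag{1}$$
$$\omega(\psi y_1-\psi y,\psi y_2-\psi y)=\omega(y_1-y,y_2-y)+O(\delta^{2+\nu}).\tag{2}$$

*Proof.* For nearby $p,q$, let $\sigma(p,q)$ be the unique small time for which $\varphi_\sigma W^s_{\rm loc}(p)$ meets $W^u_{\rm loc}(q)$. It is preserved by $\Psi$.

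Suppose $|y_q-y_p|\le\delta$. Split $y_q-y_p=v_s+v_u$ along the projections of $E^s(p)$ and $E^u(p)$ to $\mathbb R^{2m}$. By Hölder continuity, the projections of $W^s_{\rm loc}(p)$ and $W^u_{\rm loc}(q)$ meet at $c=y_p+v_s+O(\delta^{1+\nu})$. Those of $W^u_{\rm loc}(p)$ and $W^s_{\rm loc}(q)$ meet at $\tilde c=y_p+v_u+O(\delta^{1+\nu})$.

On strong leaves, $dt=-\frac12\omega(y,dy)$. Replacing an arc of bounded curvature and length $O(\delta)$ by its chord changes the integral of this form by $O(\delta^3)$. Hence
$$\sigma(p,q)=t_q-t_p-\tfrac12\omega(y_q-y_p,c)+O(\delta^3),$$
$$\sigma(q,p)=t_p-t_q+\tfrac12\omega(y_q-y_p,\tilde c)+O(\delta^3).$$
Since $c+\tilde c=y_p+y_q+O(\delta^{1+\nu})$,
$$\tfrac12\big(\sigma(p,q)-\sigma(q,p)\big)=t_q-t_p+\tfrac12\omega(y_p,y_q)+O(\delta^{2+\nu}).$$
Comparing with the same formula in $N'$ gives (1). Summing (1) over the sides of a triangle gives (2). ∎

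Call a point of $N$ *regular* if, near it, $\Psi$ is a $C^1$ diffeomorphism with $\Psi^*\alpha'=\alpha$. The regular set is open and flow-invariant.

**Lemma 2.** *There is $c_0>0$ with the following property. Suppose $K\ge1$, $K^4\rho^\nu\le c_0$, and $\psi(\bar B(y_0,\rho))\subset\bar B(\psi y_0,K\rho)$. Then the points $(t,y_0)$ are regular.*

*Proof.* Define a matrix $A(y,r)$ on the standard basis by
$$A(y,r)\mathbf e_i=\frac{\psi(y+r\mathbf e_i)-\psi(y)}r.$$
Put $K_1=\sqrt{2m}\,K+2$. Suppose $r\le\rho$ and that $A=A(y,r)$ has norm at most $K_1$. By (2), $A^*\omega=\omega+O(K^3r^\nu)$. For small $c_0$ this gives $\|A^{-1}\|\le CK$.

Let $|v|\le r$ and $w=\psi(y+v)-\psi(y)$. If $|w|\le2K_1r$, then (2) gives
$$\omega(A\mathbf e_i,w)=\omega(\mathbf e_i,v)+O(K^3r^{1+\nu})=\omega(A\mathbf e_i,Av)+O(K^3r^{1+\nu}).$$
Therefore
$$|w-Av|\le CK^4r^{1+\nu}.\tag{3}$$
For small $c_0$, this implies the strict inequality $|w|<2K_1r$. By connectedness, (3) holds on the whole ball $|v|\le r$. In particular,
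$$\|A(y,r/2)-A(y,r)\|\le CK^4r^\nu.$$

By continuity, $\|A(y,\rho)\|\le K_1-1$ for $y$ near $y_0$. For small $c_0$ we have $\sum_{j\ge0}CK^4(2^{-j}\rho)^\nu\le1$. By induction, the matrices $A(y,2^{-j}\rho)$ have norm at most $K_1$ and converge uniformly near $y_0$. Their limit is continuous and symplectic, and by (3) it is the derivative of $\psi$. Now (1) shows that $u$ is $C^1$, with $du=\frac12\omega(y,dy)-\frac12\omega(\psi,d\psi)$. This says $\Psi^*\alpha'=\alpha$. ∎

Write $[z,q]=\exp_z^{-1}q$. For small $r$ and $\xi\in\ker\alpha_z$, set
$$D(z,r)=\{q:\ d(z,q)\le r,\ d(\Psi z,\Psi q)\le r\},\qquad \mathcal N_{z,r}(\xi)=\max_{q\in D(z,r)}|d\alpha(\xi,[z,q])|.$$
Coordinate displacements agree with $[z,q]$ up to $O(r^2)$. So for $q_1,q_2\in D(z,r)$, formula (2) reads
$$d\alpha([z,q_1],[z,q_2])=d\alpha'([\Psi z,\Psi q_1],[\Psi z,\Psi q_2])+O(r^{2+\nu}).\tag{4}$$

**Lemma 3.** *There is $r_0>0$ such that $z$ is regular whenever, for some $r<r_0$,*
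$$\mathcal N_{z,r}(\xi)\ge r^{1+\nu/4}|\xi|\quad\text{for all }\xi\in\ker\alpha_z.$$

*Proof.* Let $z=(t,y)$ and $\rho=r^{1+\nu}$. Suppose $|y_1-y|\le r$ and $|\psi y_1-\psi y|\le\rho$. Apply the hypothesis to the vector $\xi$ projecting to $y_1-y$, and then use (2). This gives
$$c\,r^{1+\nu/4}|y_1-y|\le Cr\rho+Cr^{2+\nu}.$$
Thus $|y_1-y|\le K\rho<r$, where $K=Cr^{-\nu/4}$. By connectedness, $\psi^{-1}(\bar B(\psi y,\rho))\subset\bar B(y,K\rho)$. Since $K^4\rho^\nu=O(r^{\nu^2})$, Lemma 2 applies to $\Psi^{-1}$. ∎

### 2.2. Finding one good scale

Let $f=\varphi_1$ and let $\mu_0$ be any ergodic $f$-invariant probability measure. Let $\Lambda$ be the union of the sets of positive Lyapunov exponents of $\mu_0$ and $\Psi_*\mu_0$. Fix $\eta>0$ with $2\eta$ smaller than $\min\Lambda$ and than all gaps in $\Lambda$.

Write $E^s=\bigoplus E^s_\lambda$ and $E^u=\bigoplus E^u_\lambda$ for the Oseledets splittings, with exponents $-\lambda$ and $\lambda$. Let $P^s_\lambda,P^u_\lambda$ be the corresponding projections in $\ker\alpha$. The invariant form $d\alpha$ pairs $E^s_\lambda$ nondegenerately with $E^u_\lambda$, and vanishes on all other pairs of summands.

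The following is a Perron-type theorem. We include its proof.

**Lemma 4.** *For almost every $z$ and every $b\in W^s(z)\setminus\{z\}$, there are $\lambda\in\Lambda$ and $v\in E^s_\lambda(z)\setminus\{0\}$ such that*
$$[f^jz,f^jb]=Df^jv+O(e^{-(\lambda+\eta)j})\qquad(j\to\infty).\tag{5}$$
*Conversely, every such $v$ arises from some $b$. The same holds for unstable leaves with $f^{-1}$, and for the second flow.*

We call $\lambda$ the *rate* of $b$.

*Proof.* In exponential coordinates on the stable leaves along the orbit, $f$ reads $x\mapsto Df\,x+Q_j(x)$, where $Q_j(0)=0$ and $\|DQ_j(x)\|\le C|x|$. These coordinates agree with $[\cdot,\cdot]$ up to quadratic terms. Lyapunov regularity gives, for every $\epsilon>0$,
$$\|Df^{j-i}P^s_\lambda(f^iz)\|\le C_\epsilon e^{-\lambda(j-i)+\epsilon(i+j)}\qquad(i,j\ge0).$$
If $r_j=O(e^{-\beta j})$, the equation $x_{j+1}=Df\,x_j+r_j$ therefore has the solution
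$$(\mathcal S_\beta r)_j=\sum_{\lambda\ge\beta}\sum_{0\le i<j}Df^{j-i-1}P^s_\lambda r_i-\sum_{\lambda<\beta}\sum_{i\ge j}Df^{j-i-1}P^s_\lambda r_i.$$
It satisfies $|(\mathcal S_\beta r)_j|\le C_{\beta'}e^{-\beta'j}\sup_ie^{\beta i}|r_i|$ for every $\beta'<\beta$.

Given $b$, let $b_j$ be the coordinate of $f^jb$ for large $j$, and let $\lambda=\liminf(-j^{-1}\log|b_j|)$. This is positive by uniform contraction, and finite because $f^{-1}$ is Lipschitz. Then $Q_j(b_j)=O(e^{-1.9\lambda j})$, so $b_j=Df^jv+O(e^{-1.8\lambda j})$ for some $v\in E^s(z)$. By the definition of $\lambda$, the slowest component of $v$ is nonzero and has exponent $-\lambda$. Keeping only this component gives (5).

Conversely, given $v\in E^s_\lambda(z)$, consider the map
$$x\mapsto\mathcal S_{1.9\lambda}\big(1_{j\ge J}\,Q_j(Df^jv+x_j)\big)$$
on the unit ball of the norm $\sup_{j\ge J}e^{1.5\lambda j}|x_j|$. Its size and its Lipschitz constant are $O(e^{-0.3\lambda J})$. For large $J$ it has a fixed point, and $Df^jv+x_j$ is the required orbit. ∎

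Call $\lambda\in\Lambda$ *matched* if, for almost every $z$ and all $b\ne z$ in $W^s(z)$ or in $W^u(z)$,
$$\operatorname{rate}(b)\ge\lambda\iff\operatorname{rate}(\Psi b)\ge\lambda.$$
For $0<\epsilon<\eta$, let $G(\lambda,\epsilon,J)$ be the set of $y\in N$ such that, for all $j\ge J$ and $z=f^{-j}y$,
$$\mathcal N_{z,\,e^{-(\lambda-\epsilon)j}}(\xi)\ge e^{-(\lambda+\epsilon)j}|\xi|\quad\text{whenever }\xi\in\ker\alpha_z,\ |P^s_\lambda\xi|\ge\frac{|\xi|}{2m}.\tag{6}$$
This set is measurable, since $\mathcal N$ is upper semicontinuous in $(z,\xi)$ and continuous in $\xi$.

**Lemma 5.** *If $\lambda$ is matched, then $\mu_0(G(\lambda,\epsilon,J))\to1$ as $J\to\infty$.*

*Proof.* For typical $y$, choose $a_l\in W^u(y)$ whose vectors $v_l$ in Lemma 4 form a basis of $E^u_\lambda(y)$. Since $\lambda$ is matched, $f^{-j}a_l\in D(f^{-j}y,e^{-(\lambda-\epsilon)j})$ for large $j$. Uniformly for $\xi$ as in (6),
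$$\max_l|d\alpha(\xi,Df^{-j}v_l)|=\max_l|d\alpha(Df^jP^s_\lambda\xi,v_l)|\ge e^{-\lambda j-o(j)}|\xi|.$$
Replacing $Df^{-j}v_l$ by $[f^{-j}y,f^{-j}a_l]$ costs $O(e^{-(\lambda+\eta)j})|\xi|$. So (6) holds for all large $j$. ∎

**Lemma 6.** *Every $\lambda\in\Lambda$ is matched.*

*Proof.* The smallest element is matched by Lemma 4. Suppose $\lambda$ is matched. To pass to the next element, we must exclude that one of $b,\Psi b$ has rate $\lambda$ while the other has a larger rate. By symmetry, suppose that $z$ is typical, $b\in W^s(z)$ has rate $\lambda$, and $\Psi b$ has a larger rate.

Fix $\epsilon>0$ with $3\epsilon<\eta$ and $5\epsilon<\nu\lambda$. By Lemma 5 and Poincaré recurrence for $f^2$, there is $J$ such that $f^{2j}z\in G(\lambda,\epsilon,J)$ for infinitely many $j$. For large such $j$, put $r=e^{-(\lambda-\epsilon)j}$. Apply (6) at $f^jz$ to $\xi=Df^jv$, with $v$ as in (5). We obtain $q\in D(f^jz,r)$ with
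$$|d\alpha([f^jz,f^jb],[f^jz,q])|\ge e^{-(2\lambda+2\epsilon)j}-Ce^{-(2\lambda+\eta-\epsilon)j}.$$
On the other hand, $f^jb\in D(f^jz,r)$ and $d(\Psi f^jz,\Psi f^jb)\le e^{-(\lambda+\eta)j}$. By (4), the left side is at most
$$Ce^{-(2\lambda+\eta-\epsilon)j}+Ce^{-(2+\nu)(\lambda-\epsilon)j}.$$
These bounds are incompatible for large $j$. ∎

*Proof of Theorem B.* If the compact invariant set of nonregular points is nonempty, choose $\mu_0$ supported on it. Fix $\epsilon\in(0,\eta)$ with $(\lambda+\epsilon)/(\lambda-\epsilon)<1+\nu/4$ for all $\lambda\in\Lambda$. For small $r$, set
$$j_\lambda=\Big\lceil\frac{\log(1/r)}{\lambda-\epsilon}\Big\rceil.$$
Consider the points $z$ that satisfy (6) with $j=j_\lambda$ for every $\lambda$, as well as its time-reversed version with $P^u_\lambda$. By Lemmas 5 and 6 and invariance of $\mu_0$, their measure tends to $1$ as $r\to0$.

Every $\xi\in\ker\alpha_z$ has an Oseledets component of norm at least $|\xi|/2m$. Hence these points satisfy the hypothesis of Lemma 3 when $r$ is small. They are therefore regular, a contradiction.

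Finally, for a geodesic flow on an $n$-manifold, the total mass of $\alpha\wedge(d\alpha)^{n-1}$ is a dimensional constant times the Riemannian volume. ∎

## 3. A criterion for triviality

From now on, $\Psi:SM\to SM'$ conjugates the geodesic flows of closed Anosov manifolds of dimension $n=m+1\ge3$. By Theorem B, it is a $C^1$ contact diffeomorphism. Let $X$ be the geodesic vector field, $\pi$ the footpoint projection, and $V=\ker d\pi$. Define Lagrangian subspaces of $\ker\alpha_z$ by
$$V_t(z)=D\varphi_{-t}V(\varphi_tz),\qquad V_{+\infty}=E^s,\qquad V_{-\infty}=E^u.$$
Thus $V_t$ consists of the normal Jacobi fields vanishing at time $t$. We use two classical facts [Eb, Kl].

* The map $(t,z)\mapsto V_t(z)$ is continuous on $[-\infty,\infty]\times SM$, and $V_s\cap V_t=0$ for $s\ne t$.
* (Twist.) In a Lagrangian chart, $V_t$ is the graph of a symmetric matrix whose $t$-derivative is definite, for finite $t$.

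**Proposition 7.** *If $D\Psi\,V(z)\subset\bigcup_{t\in[-\infty,\infty]}V'_t(\Psi z)$ for every $z$, then $\Psi$ is trivial.*

*Proof.* **Step 1: the focal time.** The Lagrangian $L=D\Psi\,V(z)$ is transverse to $V'_{\pm\infty}$, because $\Psi$ preserves the strong foliations. By the twist property, the real $t$ with $L\cap V'_t\ne0$ form a discrete set. A real vector space is not a countable union of proper subspaces. Hence $L=V'_{\tau(z)}(\Psi z)$ for a unique real $\tau(z)$. Uniqueness and compactness of $[-\infty,\infty]$ show that $\tau$ is continuous.

**Step 2: $\tau$ is constant on each fibre.** The submanifold $\Psi(S_xM)$ is $C^1$ and Legendrian. Near any of its points, choose coordinates with $\alpha'=dt-p\cdot dq$ in which it is $\{t=b(q),\ p=\nabla b(q)\}$. Here $q\in\mathbb R^m$ and $b\in C^2$. Step 1 says
$$\nabla^2b=S(q,b,\nabla b,\tau),\tag{7}$$
where $S$ is smooth and $\partial_\tau S$ is definite. After a linear change of $q$, we may assume $\partial_\tau S=\pm I$ at the base point.

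Let $\beta=\delta_hb$ be a difference quotient. It is bounded in $C^1$, uniformly in $h$. For any $\epsilon>0$, on a small enough neighbourhood, (7) gives
$$\nabla^2\beta=(\pm I+O(\epsilon))\,\delta_h\tau+O(1).$$
So the trace-free part satisfies $|(\nabla^2\beta)^\circ|\le C\epsilon|\nabla^2\beta|+C$. For $w\in C_c^2(\mathbb R^m)$, Plancherel's theorem gives
$$\|(\nabla^2w)^\circ\|_{L^2}^2=(1-1/m)\|\nabla^2w\|_{L^2}^2.$$
Apply this to a cutoff times $\beta$. Since $m\ge2$, we can absorb the $\epsilon$ term and bound $\nabla^2\beta$ in $L^2_{\rm loc}$, uniformly in $h$. Thus $b\in H^3_{\rm loc}$ and $\tau\in H^1_{\rm loc}$, and (7) can be differentiated almost everywhere.

Fix such a point $q_0$. The image of a suitable fibre of $SM'$ under $\varphi'_{-\tau(q_0)}$ is a smooth Legendrian tangent to $\Psi(S_xM)$ there. It is given by a function $\tilde b$ that has the same $2$-jet as $b$ at $q_0$ and solves (7) with the constant $\tau(q_0)$. Subtracting the differentiated equations at $q_0$ gives
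$$\partial_i\partial_j\partial_k(b-\tilde b)=(\partial_\tau S)_{ij}\,\partial_k\tau.$$
The left side is symmetric in $j,k$. Multiplying by $(\partial_\tau S)^{-1}$ gives $\delta_{ij}\partial_k\tau=\delta_{ik}\partial_j\tau$. Taking $i=j\ne k$ shows $\nabla\tau=0$ almost everywhere.

Thus $\tau=\tau(x)$. The connected manifold $\varphi'_{\tau(x)}\Psi(S_xM)$ is tangent to $V'$, so it lies in the fibre over a single point $F(x)$.

**Step 3: $\tau$ is constant.** Take two pointwise distinct local unit vector fields $v_1,v_2$. In a chart of $M'$, the $C^1$ map
$$(x,s)\mapsto\pi\varphi'_s\Psi(v_1(x))-\pi\varphi'_s\Psi(v_2(x))$$
vanishes at $s=\tau(x)$. Its $s$-derivative there is a difference of distinct unit vectors. The implicit function theorem, applied to one component, shows that $\tau$ is $C^1$. Hence so is $F$.

Differentiating $F(\pi v)=\pi\varphi'_{\tau(\pi v)}\Psi(v)$ along the flow gives
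$$dF(v)=(1+d\tau(v))\,\varphi'_\tau\Psi(v).$$
Since $|dF(v)|=|dF(-v)|$, we get $d\tau=0$. So $dF=\varphi'_\tau\Psi$ is a bijection of unit tangent bundles. Therefore $F$ is an isometry, and it is smooth by the Myers–Steenrod theorem. ∎

## 4. Separating the two X-ray transforms

Let $\mu$ be the Liouville probability measure. For a symmetric $2$-tensor $h$, put $\pi_2^*h(v)=h(v,v)$, and let $\pi_{2*}$ be the adjoint of $\pi_2^*$. Both maps are bounded on every Sobolev space. By Liverani [Li], correlations of $C^1$ functions $a,w$ are bounded by $Ce^{-c|s|}\|a\|_{C^1}\|w\|_{C^1}$. Guillarmou's operator is given by
$$\langle\Pi a,w\rangle=\int_{\mathbb R}\Big(\int(a\circ\varphi_s)\,w\,d\mu-\int a\,d\mu\int w\,d\mu\Big)\,ds.$$
We use the following known properties.

* **(P1)** [Gu, Theorem 1.1; GL, §3.1] For every $s>0$, the operator $\Pi:H^s\to H^{-s}$ is bounded and symmetric. It satisfies $X\Pi=0$, and $\Pi Xu=0$ when $u,Xu\in H^s$.
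* **(P2)** [Gu, Theorem 3.5; GoL] The operator $\pi_{2*}\Pi\pi_2^*$ is pseudodifferential of order $-1$. The kernel of its principal symbol at $\xi$ consists of the symmetric products $\xi\odot\zeta$, with $\zeta$ a covector.
* **(P3)** [DZ, Proposition 3.3; Gu] Let $E_s^*,E_u^*$ be the annihilators of $\mathbb RX\oplus E^s$ and $\mathbb RX\oplus E^u$. Each pair of covectors in $\operatorname{WF}'(\Pi)$ either lies on one orbit of the lifted flow and annihilates $X$, or belongs to $(E_u^*\times E_s^*)\cup(E_s^*\times E_u^*)$.

Let $\Sigma\subset T^*SM$ be the closed cone of covectors that annihilate $\mathbb RX\oplus V_t$ for some $t\in[-\infty,\infty]$. Integration over the fibres retains only covectors annihilating $V$, and no nonzero covector in $E_s^*\cup E_u^*$ does so. Hence (P3) gives
$$\operatorname{WF}'(\pi_{2*}\Pi)\subset T^*M\times(\Sigma\setminus0).\tag{8}$$

We also need to know that close returns are rare. Fix $s_0>0$ smaller than the injectivity radius of $g$. Let $R(\rho,T)$ be the set of $z\in SM$ such that $d(\pi\varphi_sz,\pi z)\le\rho$ for some $s$ with $s_0\le|s|\le T$.

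**Lemma 8.** *There are $C,c>0$ such that $\mu(R(\rho,T))\le CT\rho^c$ for $T\ge1$ and small $\rho$.*

*Proof.* Let $a_j(\rho)$ be the measure of the points with such a return at a time $j\le|s|\le j+1$. A return within $\rho$ stays within $2\rho$ for a time at least $\rho$. Thus
$$a_j(\rho)\le\rho^{-1}\int_{\max(s_0/2,\,j-1)\le|s|\le j+2}\mu\{z:d(\pi\varphi_sz,\pi z)\le2\rho\}\,ds.$$

In the universal cover, $\exp_x$ is a diffeomorphism, and at most $Ce^{Cj}$ lifts of $B(x,2\rho)$ are relevant. The Jacobian of $(v,s)\mapsto\exp_x(sv)$ is at least $ce^{-C|s|}$, because $V_{-s}$ is uniformly transverse to $V$ for $|s|\ge s_0/2$. Therefore
$$a_j(\rho)\le Ce^{Cj}\rho^{n-1}.$$
Alternatively, cover $M$ by $O(\rho^{-n})$ bump functions at scale $\rho$ and use exponential mixing. This gives
$$a_j(\rho)\le C\rho^{n-1}+C\rho^{-n-3}e^{-cj}.$$

For $j\le\epsilon\log(1/\rho)$, with $\epsilon$ small, use the first bound. For larger $j$, use $a_j(\rho)\le a_j(\rho^{\epsilon'})$ and the second bound, with $\epsilon'\ll\epsilon$. In both cases $a_j(\rho)$ is bounded by a constant times a fixed positive power of $\rho$. Sum over $j\le T$. ∎

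For a symmetric $2$-tensor $h$ on $M$, define
$$\mathcal Th=\Pi'\big((\pi_2^*h)\circ\Psi^{-1}\big).$$
By (P1), $\|\mathcal Th\|_{H^{-1}}\le C\|h\|_{C^3}$.

**Proposition 9.** *Suppose $\Psi$ is nontrivial. For every $\ell\ge1$ and $\eta>0$, there are an $\ell$-dimensional space $E$ of smooth symmetric $2$-tensors on $M$ and functions $w_1,\dots,w_\ell\in C^\infty(SM')$ such that*
$$\|\pi_{2*}\Pi'w_i\|_{H^2}\le\eta,\qquad \max_i|\langle\mathcal Th,w_i\rangle|\ge3\|h\|_{C^3}\quad\text{for all }h\in E.$$

*Proof.* **Step 1: test functions.** For a Lagrangian $L\subset\ker\alpha'$, the map $v\mapsto d\alpha'(v,\cdot)$ identifies $L$ with the annihilator of $\mathbb RX'\oplus L$. By Proposition 7, at some point there is therefore a covector outside $\Sigma'$ that annihilates $\mathbb RX'\oplus D\Psi\,V$.

Choose a small flow box centred at this point, with coordinates $(t,y)$ such that $X'=\partial_t$ and $d\mu'=dt\,dy$. The covector has the form $(0,\xi_0)$. After shrinking the box, choose a small symmetric neighbourhood $O$ of $\{\pm\xi_0\}$ such that $\{0\}\times\bar O$ misses $\Sigma'$ over the whole box. Fix cutoffs $\chi(t)$ and $\chi_1(y)$ for the box, with $\int\chi=1$ and $\chi_1=1$ near $0$.

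Let $P=\pi\circ\Psi^{-1}$, a $C^1$ submersion. For $(t_0,y_0)$ near the centre, put $x_0=P(t_0,y_0)$. Take real functions $B\in C_c^\infty(\mathbb R^n)$ and $W$ with $\widehat W\in C_c^\infty(O)$. Using a chart of $M$, define
$$\phi_r(x)=r^{-1}B\Big(\frac{x-x_0}r\Big),\qquad w_r(t,y)=r^{-2m}\chi(t)\chi_1(y)\,W\Big(\frac{y-y_0}r\Big).$$
The function $w_r$ is a superposition of cut-off plane waves with frequencies in $\{0\}\times r^{-1}O$. By (8) and nonstationary phase,
$$\|\pi_{2*}\Pi'w_r\|_{H^2}=O(r^\infty).\tag{9}$$

**Step 2: the pairing.** We claim that for almost every $(t_0,y_0)$ near the centre, and for all $B,W$,
$$\langle\mathcal T(\phi_rg),w_r\rangle\longrightarrow\int_{\mathbb R^{2m}}\widetilde B(v)W(v)\,dv,\qquad \widetilde B(v)=\int_{\mathbb R}B\big(DP_{(t_0,y_0)}(\sigma,v)\big)\,d\sigma,\tag{10}$$
as $r=2^{-j}\to0$.

Here $\mathcal T(\phi_rg)=\Pi'(\phi_r\circ P)$. The $C^1$ norms of $\phi_r\circ P$ and $w_r$ are bounded by fixed powers of $1/r$. By exponential mixing, we may restrict the integral defining $\Pi'$ to $|s|\le T=C_0\log(1/r)$, with error $o(1)$. The product of the means contributes $O(Tr^{n-1})=o(1)$.

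What remains is an integral of $\phi_r$ along the unit speed $g$-geodesics $s\mapsto P\varphi'_s(t_0,y)$, weighted by $w_r$. Each unit time interval on such a geodesic contributes $O(1)$. In particular,
$$I_r(y)=\int_{|s|\le s_0}\phi_r(P\varphi'_s(t_0,y))\,ds$$
is uniformly bounded. Substituting $s=r\sigma$ shows that $I_r(y_0+rv)\to\widetilde B(v)$. By dominated convergence, the times $|s|\le s_0$ give the limit in (10).

The times $s_0\le|s|\le T+1$ contribute $O(T)$ on each geodesic. The region $|y-y_0|>r^{1/2}$ is negligible, because $W$ is Schwartz. In the complementary region, and for small $r$, a nonzero contribution forces $(t_0,y)\in\Psi R(r^{1/3},T+1)$. So the remaining error is at most a constant times
$$\mathcal E_r(t_0,y_0)=T\int r^{-2m}\Big(1+\frac{|y-y_0|}r\Big)^{-2m-1}1_{\Psi R(r^{1/3},T+1)}(t_0,y)\,dy.$$
By Theorem B, $\Psi_*\mu=\mu'$. Lemma 8 then gives $\iint\mathcal E_r\,dt_0\,dy_0\le CT^2r^{c/3}$. This is summable over $r=2^{-j}$, so $\mathcal E_r\to0$ almost everywhere. This proves (10).

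**Step 3: conclusion.** Fix such a point $(t_0,y_0)$. Let $L\subset\mathbb R^{2m}$ be the projection of $\ker DP=D\Psi\,V$ at this point. If the point is close enough to the centre, the annihilator $L^\perp$ meets $O$.

As $B$ varies, $\widetilde B$ ranges over all of $C_c^\infty(\mathbb R^{2m}/L)$. So the limit in (10) vanishes for all $B$ only when $\widehat W|_{L^\perp}=0$. Choose $W_1,\dots,W_\ell$ with linearly independent restrictions $\widehat W_i|_{L^\perp}$. We can then choose $B_1,\dots,B_\ell$ such that the matrix of limits is the identity.

Let $E$ be the span of the corresponding tensors $\phi_{r,j}\,g$. Their $C^3$ norms are $O(r^{-4})$. For small dyadic $r$, therefore,
$$\max_i|\langle\mathcal Th,w_{r,i}\rangle|\ge cr^4\|h\|_{C^3}\qquad(h\in E).$$
Take $w_i=r^{-5}w_{r,i}$ with $r$ small, and use (9). ∎

## 5. Proof of Theorem A

We need three more known results, valid on any closed Anosov manifold.

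* **Length expansion** [GL, Proposition 2.1]. Let $\gamma_c$ be the $g$-geodesic in the class $c$. Uniformly in $c$ and in $C^3$-small $h$,
$$\Big|L_{g+h}(c)-L_g(c)-\tfrac12\int_{\gamma_c}\pi_2^*h\Big|\le C\|h\|_{C^3}^2\,L_g(c).$$
* **Approximate Livšic theorem** [GoL, Theorem 1.2]. There are $\beta,\theta,C>0$ with the following property. If $\|a\|_{C^1}\le1$ and all closed-orbit averages of $a$ have modulus at most $\delta$, then $a=Xu+b$, with $u,Xu\in C^\beta$ and $\|b\|_{C^\beta}\le C\delta^\theta$.
* **Slice lemma** (Ebin; see [GL, Lemma 4.1]). Every metric close enough to an Anosov metric $\hat g$ can be pulled back by a diffeomorphism to a metric in $\ker\operatorname{div}_{\hat g}$. For smooth metrics, the diffeomorphism is smooth by elliptic regularity.

On each manifold, fix a background metric to define norms, and an orthonormal eigenbasis of its connection Laplacian on symmetric $2$-tensors. Let $\kappa_d(k)\in\mathbb R^d$ denote the first $d$ coefficients of $k$ in this basis. Fix also a countable dense set of smooth symmetric $2$-tensors on $M$. Call a subspace *rational* if it is spanned by finitely many of them.

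Since $n\ge3$, we have $\pi_1(SM)=\pi_1(M)$. So $\Psi$ induces an isomorphism $\iota:\pi_1(M)\to\pi_1(M')$, up to conjugation, and $L_g=L_{g'}\circ\iota$.

**Proposition 10.** *Suppose $\Psi$ is nontrivial, and let $\hat g$ be any metric on $M'$. There are integers $d,K$, a rational number $\epsilon>0$, and a rational subspace $E$ of dimension $d+1$ with the following property. Let $h,k$ be smooth symmetric $2$-tensors on $M,M'$ such that*
$$\|h\|_{C^3}<\epsilon,\qquad \|k\|_{C^K}<\epsilon,\qquad \operatorname{dist}_{C^3}(h,E)\le\epsilon\|h\|_{C^3},$$
$$\operatorname{div}_{\hat g}k=0,\qquad L_{g+h}=L_{g'+k}\circ\iota.$$
*Then $\|h\|_{C^3}\le|\kappa_d(k)|$.*

*Proof.* Put $\delta=\|h\|_{C^3}+\|k\|_{C^3}$. The function $\pi_2^*k-(\pi_2^*h)\circ\Psi^{-1}$ has $C^1$ norm $O(\delta)$. By the length expansion at $g$ and at $g'$, its closed-orbit averages are $O(\delta^2)$. The approximate Livšic theorem and (P1) give
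$$\|\Pi'\pi_2^*k-\mathcal Th\|_{H^{-1}}\le C\delta^{1+\theta}.$$
For a sufficiently large $K\ge3$, Sobolev embedding and interpolation give $\|k\|_{C^3}^{1+\theta}\le C\|k\|_{H^{-2}}\|k\|_{C^K}^\theta$. Hence
$$\|\Pi'\pi_2^*k-\mathcal Th\|_{H^{-1}}\le C\epsilon^\theta\big(\|h\|_{C^3}+\|k\|_{H^{-2}}\big).\tag{11}$$

For $\xi\ne0$, the principal symbol of $\operatorname{div}_{\hat g}$ is injective on the tensors $\xi\odot\zeta$. By (P2), the operators $\pi_{2*}\Pi'\pi_2^*$ and $\operatorname{div}_{\hat g}$ thus form an overdetermined elliptic system. Since $\operatorname{div}_{\hat g}k=0$,
$$\|k\|_{H^{-2}}\le C\big(\|\Pi'\pi_2^*k\|_{H^{-1}}+\|k\|_{H^{-3}}\big).$$
We have $\|k\|_{H^{-3}}\le\epsilon_d\|k\|_{H^{-2}}+C|\kappa_d(k)|$, where $\epsilon_d\to0$ as $d\to\infty$. Fix $d$ large enough to absorb the $\epsilon_d$ term. Combining with (11), we obtain for all small $\epsilon$
$$\|k\|_{H^{-2}}\le C_1\big(\|h\|_{C^3}+|\kappa_d(k)|\big).\tag{12}$$
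The constants $d$ and $C_1$ have been fixed before choosing $E$.

Apply Proposition 9 with $\ell=d+1$ and a small $\eta$. Perturb $E$ to a rational subspace, on which the lower bound holds with $2$ in place of $3$. If $\epsilon$ is small, the condition on $\operatorname{dist}(h,E)$ gives $\|h\|_{C^3}\le\max_i|\langle\mathcal Th,w_i\rangle|$. By symmetry of $\Pi'$,
$$|\langle\Pi'\pi_2^*k,w_i\rangle|=|\langle k,\pi_{2*}\Pi'w_i\rangle|\le C\eta\|k\|_{H^{-2}}.$$
So (11) yields
$$\|h\|_{C^3}\le C\eta\|k\|_{H^{-2}}+C\epsilon^\theta\max_i\|w_i\|_{H^1}\big(\|h\|_{C^3}+\|k\|_{H^{-2}}\big).$$
Choose first $\eta$ and then $\epsilon$ small. By (12), the right side is then at most $\frac12(\|h\|_{C^3}+|\kappa_d(k)|)$. ∎

*Proof of Theorem A.* Let $\mathcal B\subset\mathcal A(M)$ be the set of metrics admitting a nontrivial conjugacy to some closed Anosov manifold. We show that $\mathcal B$ is meagre.

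There are countably many closed manifolds $M'$ up to diffeomorphism; fix one of each type. For each, there are countably many isomorphisms $\iota$. By the slice lemma and second countability, each $M'$ carries a countable set of metrics $\hat g$ such that every Anosov metric on $M'$ is isometric to one in some $\ker\operatorname{div}_{\hat g}$.

For each $g\in\mathcal B$, choose a partner $g'$ in one of these slices, together with a nontrivial conjugacy. Give $g$ the label
$$(M',\iota,\hat g,d,K,\epsilon,E,U).$$
Here $d,K,\epsilon,E$ come from Proposition 10. The set $U$ contains $g'$ and belongs to a fixed countable cover of $\mathcal A(M')$ by sets of $C^K$-diameter less than $\epsilon$. There are countably many labels. It therefore suffices to show that the metrics with a given label form a nowhere dense set.

Suppose they do not. Their closure then contains a $(d+1)$-dimensional cube in a translate of $E$, of $C^3$-diameter less than $\epsilon/2$. For every integer $J$, this cube contains $J^{d+1}$ points with mutual distances at least $2c/J$, where $c>0$ is independent of $J$. Approximate these points by metrics $g_i$ with the given label, so closely that for $i\ne j$,
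$$c/J\le\|g_j-g_i\|_{C^3}<\epsilon,\qquad \operatorname{dist}_{C^3}(g_j-g_i,E)\le\epsilon\|g_j-g_i\|_{C^3}.$$
Proposition 10 applies at the pair $(g_i,g_i')$, with $h=g_j-g_i$ and $k=g_j'-g_i'$. It gives
$$|\kappa_d(g_j')-\kappa_d(g_i')|\ge c/J.$$
So the bounded set $\kappa_d(U)\subset\mathbb R^d$ contains $J^{d+1}$ points that are $c/J$-separated. It can contain only $O(J^d)$ such points, a contradiction for large $J$.

Take $\mathcal R=\mathcal A(M)\setminus\mathcal B$. The assertions about marked length spectra follow from the existence of the conjugacies recalled in the introduction. When $M'=M$, the resulting isometry induces an inner automorphism of $\pi_1(M)$. It is homotopic to the identity because $M$ is aspherical. ∎

## 6. Proof of Theorem C

We use the gluing idea of [CEG, EL]. Let $g_*$ be a simple metric on $D$. By Chen, Erchenko and Gogolev [CEG, Theorem A], $(D,g_*)$ embeds isometrically as a domain in a closed Anosov manifold $M$.

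A continuous linear extension operator identifies the space of smooth symmetric $2$-tensors on $M$ with a product of two separable Fréchet spaces: the tensors on $D$, and the tensors on $M$ vanishing on $D$. The set $\mathcal A(M)$ is open in this product. By the Kuratowski–Ulam theorem, all metrics $g$ in a neighbourhood of $g_*$, apart from a meagre set, have an extension in $\mathcal R$. Countably many such neighbourhoods cover the simple metrics. So it suffices to show that each such $g$ is boundary rigid.

Let $g'$ be simple with the same boundary distances as $g$. After a diffeomorphism fixing $\partial D$, the two metrics have the same infinite jet along $\partial D$ [LSU]. Their geodesics also have the same exit vectors and travel times [Mi]. Extend $g$ to an element of $\mathcal R$, and extend $g'$ by the same metric outside $D$. The second extension is smooth.

Every geodesic leaves $D$. Define
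$$\Psi(z)=\varphi'_t\varphi_{-t}z,\qquad\text{where }t\text{ is any time with }\pi\varphi_{-t}z\notin D.$$
This is independent of $t$, because the exit vectors and travel times agree. Locally $t$ can be taken constant, so $\Psi$ is smooth, and so is its inverse, which is defined in the same way. Thus $\Psi$ is a smooth conjugacy, and the extension of $g'$ is Anosov.

By Theorem A, $\Psi=\varphi'_\tau\circ dF$ for an isometry $F$. Both $\Psi$ and $dF$ commute with $v\mapsto-v$. Hence $\varphi'_\tau=\varphi'_{-\tau}$, which forces $\tau=0$. Since $\Psi$ is the identity over $M\setminus D$, so is $F$. Therefore $F$ restricts to an isometry $(D,g)\to(D,g')$ fixing $\partial D$ pointwise. ∎
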